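\documentclass[11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rb}{\overline\rho}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ob}{ob}

\title{Lifting Mod $2$ Galois Representations to the $2$-adic Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Scavia, mod $2$ Galois representations of global fields lift modulo $4$.
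We show that every representation over $\F_2$ of the absolute Galois group of a global function field lifts to $\Z_2$, and that the same holds over a number field for representations unramified above $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field with absolute Galois group $\Gamma$, let $k$ be a finite field of characteristic $p$, and let $\rb \colon \Gamma \to \GL_n(k)$ be a representation (always assumed continuous).
The lifting problem asks whether $\rb$ is the reduction of a representation over the Witt vectors $W(k)$, or at least over $W(k)/p^2$.
Lifts modulo $p^2$ were constructed by Khare \cite{Kh} for $n=2$, and in further cases by B\"ockle \cite{Bo} and by Khare and Larsen \cite{KL}.
Over arbitrary fields they need not exist, see \cite{MS}.
Ramakrishna's method gives lifts to characteristic zero under hypotheses on $p$ and on the image of $\rb$, see \cite{Ra, KLR, FKP}, and see \cite{NP, A1, A2} for recent work.

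Scavia \cite{Sc} found that over global fields the prime $2$ is exceptional.
For every odd $p$ there are representations that do not lift modulo $p^2$, but every mod $2$ representation lifts modulo $4$.
Khare and Larsen \cite[Section 2]{KL} ask whether a group whose representations all lift to Witt vectors of length two must have all of them lifting to $W(k)$.
Scavia's theorem raises this problem for $\Gamma$ at the prime $2$, where to our knowledge it is open even modulo $8$.
For $k=\F_2$ we solve it over all function fields, and over number fields under a condition at $2$.
We write $\Gamma_v$ for a decomposition group at a place $v$.

\begin{thm} \label{Main}
Let $K$ be a global field and let $\rb \colon \Gamma \to \GL_n(\F_2)$ be a representation.
If $K$ is a number field, assume that $\rb(\Gamma_v)$ is cyclic for every $v \mid 2$, as happens when $\rb$ is unramified above $2$.
Then $\rb$ lifts to a representation $\Gamma \to \GL_n(\Z_2)$.
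\end{thm}

There is no hypothesis on the global image of $\rb$ or on its ramification away from $2$, and the coefficient ring is not enlarged.
The lift may ramify at infinitely many places.
We do not treat larger fields $k$, and we do not know whether the condition above $2$ can be removed.
Without it we still obtain a local-global principle.
Let $\chi$ be the $2$-adic cyclotomic character, put $m = n(n-1)/2$, and call a representation $\rho$ over $\Z_2$ or $\Z/2^r$ \emph{normalized} if $\chi^{-m}\det \rho$ takes values in $\{\pm 1\}$.

\begin{thm} \label{LocalGlobal}
Let $K$ be a global field of characteristic different from $2$, let $n \geq 3$, and let $\rb \colon \Gamma \to \GL_n(\F_2)$ be a representation.
Then $\rb$ has a normalized lift to $\Z_2$ if and only if it has a lift modulo $4$ whose restriction to every $\Gamma_v$ has a normalized lift to $\Z_2$.
\end{thm}

We find a suitable lift modulo $4$ using a central extension of $\GL_n(\Z/4)$.
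Its local invariants are computed as commutators and then summed, a technique used for $3$-manifolds in \cite{SS}; the resulting quadratic forms are akin to those of \cite{PR}.
The higher obstructions are removed by allowing ramification at primes with prescribed quadratic residue symbols.
As in \cite{KLR}, new primes are added at each step.

\section{A central extension of $\GL_n(\Z/4)$}

Until the last section we assume that $n \geq 3$ and that $K$ has characteristic different from $2$.
Put $A = M_n(\F_2)$ and $\g = \mathfrak{sl}_n(\F_2)$, and denote the matrix units by $E_{ij}$.
We identify $A$ with its dual by the trace form.

The group $K_2(\Z/4)$ has order $2$ and is generated by $\{-1,-1\}$, and $K_2(\Z_2)$ is generated by symbols, see \cite{DS}.
Pulling back the Steinberg extension of $\SL(\Z/4)$ along $\iota(g) = \operatorname{diag}(g, \det g^{-1})$, we get a central extension $\mathcal G$ of $\GL_n(\Z/4)$ by $\Z/2$.
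For a representation $\rho$ over $\Z/4$, let $\kappa(\rho)$ be the obstruction to lifting $\rho$ to $\mathcal G$.

\begin{prop} \label{Form}
For $X,Y \in A$, the commutator of lifts to $\mathcal G$ of $1+2X$ and $1+2Y$ is
\[
B(X,Y) = \tr(XY) + \tr X \tr Y.
\]
\end{prop}

\begin{proof}
For large odd $N$, commutators in the Steinberg group define an invariant bilinear form on the absolutely irreducible $\SL_N(\F_2)$-module $\mathfrak{sl}_N(\F_2)$.
It is nonzero, since $\{-1,-1\}$ is the commutator of lifts of $\operatorname{diag}(-1,-1,1)$ and $\operatorname{diag}(-1,1,-1)$.
Hence it is the trace form, and we pull back along $\iota$.
\end{proof}

For commuting $g,h \in \GL_n(\Q_2)$, let $g \star h \in \Z/2$ be the image under the Hilbert symbol $K_2(\Q_2) \to \Z/2$ of the commutator of lifts of $\iota(g)$ and $\iota(h)$.
In each variable, this is a homomorphism on the centralizer of the other.
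The Hilbert symbol of two units is nontrivial exactly when both are $-1$ modulo $4$.
So for $g,h \in \GL_n(\Z_2)$, the element $g \star h$ is also the commutator of lifts to $\mathcal G$ of their reductions.

We need two more facts about commutators. The first is a variant of a result in \cite{BGS}.

\begin{prop} \label{Bracket}
Let $M$ be $\g$ or $A$. The bracket $A \otimes M \to \g$ is surjective, and its kernel is spanned by the tensors $X \otimes Y$ with $X$ of rank one and $XY=YX$.
\end{prop}

\begin{proof}
Surjectivity is clear from $[E_{ii},E_{ij}] = E_{ij}$ and $[E_{ij},E_{ji}] = E_{ii}+E_{jj}$.
Let $M = \g$, and work modulo the span of the stated tensors.
For distinct $i,j,l$, expand the tensors of the commuting pairs
\begin{gather*}
(E_{ii}+E_{ij},\ E_{il}+E_{jl}), \qquad (E_{ll}+E_{jl},\ E_{il}+E_{ij}), \\
(E_{ii}+E_{il},\ E_{ii}+E_{il}+E_{jj}), \qquad (E_{ll}+E_{il},\ E_{ll}+E_{il}+E_{jj}).
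\end{gather*}
For every diagonal $H \in \g$ with $H_{ii} \neq H_{ll}$ we get
\[
E_{ij} \otimes E_{jl} = E_{ii} \otimes E_{il} = E_{il} \otimes H = E_{ll} \otimes E_{il} = E_{jl} \otimes E_{ij}.
\]
The quotient is spanned by these $n(n-1)$ elements and by the $u_{ij} = E_{ij} \otimes E_{ji}$.
Conjugating the first equality by $1+E_{li}$ gives $u_{ij} + u_{lj} = u_{li}$.
Thus $u_{li} = u_{il}$, and the $u_{1j}$ span all the $u_{ij}$.
The quotient has dimension at most $n^2-1$, as required.
The case $M=A$ follows because each $E_{ij}$ commutes with some $E_{ll}$, which has trace $1$.
\end{proof}

\begin{prop} \label{Frattini}
Let $r \geq 2$, and let $H$ be a subgroup of $\{g \in \GL_n(\Z/2^r) : g \equiv 1 \bmod 2, \ \det g = \pm 1\}$ that maps onto $1+2A$ modulo $4$. Then this map identifies $H^{\mathrm{ab}}$ with $A$.
\end{prop}

\begin{proof}
The congruence filtration of the larger group has quotients $A, \g, \g, \dots$, and $[A,A] = [A,\g] = \g$.
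By induction, $[H,H]$ covers every quotient after the first.
\end{proof}

\section{Local lifts}

We call a finite place \emph{odd} if its residue field has odd order $q$.
At such a place, let $I$ be the inertia group and let $\sigma$ be a Frobenius element.
We have $I = P \rtimes \langle \tau \rangle$, where $P$ has order prime to $2$ and $\tau$ topologically generates a copy of $\Z_2$.
Put $U = 1+4\Z_2$, and let $\varphi$ be the Frobenius automorphism of $\Q_2^{\mathrm{ur}}$.
We will use that
\begin{equation} \label{Numerical}
m \equiv \sum_i n_i(n_i-1)/2 \pmod e \quad \text{if } n = \sum_i n_i \text{ and } e \text{ divides every } n_i.
\end{equation}
The first proposition is needed only for wild ramification.

\begin{prop} \label{Wild}
Let $v$ be odd, and let $R$ be a $d$-dimensional representation of $\Gamma_v$ over $\Q_2$.
Suppose that the absolutely irreducible constituents of $R|_P$ form one orbit under $\Gamma_v$ and $\varphi$.
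Let $\theta$ be one of them, with multiplicity $\mu$ and stabilizer $\Gamma_\theta$, and let $\lambda$ be the determinant of $\Gamma_\theta$ on the $\theta$-isotypic part.
Suppose that $e = [I : I \cap \Gamma_\theta] > 1$. Then
\[
\det R(\sigma) \in \pm U^e \ \text{ if } \lambda(\tau^e) = 1, \qquad \det R(\sigma) \in \pm q^{d/2} U^e \ \text{ if } \lambda(\tau^e) = (-1)^\mu.
\]
\end{prop}

\begin{proof}
Note that $e$ is a power of $2$ and $\deg \theta$ is odd.
Let $K_\theta$ be the fixed field of $\Gamma_\theta$, with uniformizer $\varpi$.
Let $f \geq 1$ be minimal such that $\varphi^f \theta = \gamma \theta$ for some $\gamma \in \Gamma_v$.
Then $\gamma$ preserves $K_\theta$, and $d = f [K_\theta : K_v] \mu \deg \theta$.
We claim that
\begin{equation} \label{Square}
2^f \gamma^{-1}(\varpi)/\varpi \text{ is a square in the residue field of } K_\theta.
\end{equation}

Choose a finite Galois extension $F/K_v$ containing $K_\theta$ through whose group $\theta$ factors.
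Let $N$ be an odd multiple of $q$ and of the order of the image of $P$.
The group $\Gal(F/K_v) \times (\Z/N)^\times$ acts on the characters of this image, the second factor acting on their values.
Put $\tau' = \tau^{e/2}$.
The character $\Theta = \theta \cdot \overline{\tau' \theta}$ has odd degree and no trivial constituent.
It is fixed by the group $H$ generated by $\Gal(F/K_\theta) \times 1$, $(\gamma^{-1},2^f)$ and $(\tau',-1)$, in which $\Gal(F/K_\theta) \times 1$ is normal.
The quadratic residue symbol of $a \delta(\varpi)/\varpi$ is a character of $(\delta,a) \in H$.
It suffices to show that it is trivial on a Sylow $2$-subgroup $H_2$ containing $(\tau',-1)$.

As $\deg \Theta$ is odd, $H_2$ fixes an irreducible constituent $\theta'$ of $\Theta$.
If $\theta'$ were tame it would be fixed by $\tau'$, so it would be a real linear character of odd order, hence trivial.
So the last ramification group $G_i$ of $F/K_v$ on which $\theta'$ is nontrivial has $i \geq 1$.
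On $G_i$, the character $\theta'$ is the sum of an odd number of nontrivial characters of $G_i/G_{i+1} \subseteq \fm_F^i/\fm_F^{i+1}$, each with an odd number of extensions to the larger group.
Thus $H_2$ fixes a nontrivial character of $\fm_F^i/\fm_F^{i+1}$.
By trace duality, we get $z \in F^\times/(1+\fm_F)$ with $a\delta(z) = z$ for all $(\delta,a) \in H_2$.

The group $Q = H_2 \cap \Gal(F/K_\theta)$ is a Sylow $2$-subgroup of $\Gal(F/K_\theta)$.
Since $1+\fm_F$ is uniquely $2$-divisible, $z$ comes from $F^Q$.
Its norm $z'$ to $K_\theta$ satisfies $a^h\delta(z') = z'$ modulo principal units, where $h = [F^Q : K_\theta]$ is odd.
Taking $(\tau',-1)$ shows that $z'$ has odd valuation.
Hence $\delta(\varpi)/\varpi$ has the same residue symbol as $\delta(z')/z' = a^{-h}$, proving \eqref{Square}.

Replace $\lambda$ by an odd power that is trivial on $P$, view it as a character of $K_\theta^\times$, and put $u = \lambda(\varpi)$.
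Since $R$ is defined over $\Q_2$, we have $\varphi^f(u) = \lambda(\gamma^{-1}\varpi) = \pm u$.
By the formula for the determinant of an induced representation, an odd power of $\det R(\sigma)$ equals $\pm w^{e/2}$, where $w = \prod_{i=0}^{f-1} \varphi^i(u^2)$.
If $\varphi^f(u) = u$ then $w$ is a square.
Otherwise $u^2$ is the unramified nonsquare class in the fixed field of $\varphi^f$, and $w$ is $5$ times a square.

This proves the first assertion, and the second for even $\mu$, as then $e \mid d/2$.
If $\mu$ is odd and $\lambda(\tau^e) = -1$, then $\lambda$ is the quadratic residue symbol on units.
By \eqref{Square}, $\varphi^f(u) = -u$ exactly when $d/e$ is odd and $q \equiv \pm 3 \bmod 8$.
So $w$ is $\pm q^{d/e}$ times a square.
\end{proof}

The next construction adapts the minimally ramified lifts of \cite[Section 2.4.4]{CHT}.

\begin{prop} \label{Minimal}
Let $v$ be odd. Then $\rb|_{\Gamma_v}$ has a normalized lift $\rho_v$ to $\Z_2$ with unramified determinant and the following property.
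For every unramified $x \in H^1(\Gamma_v,A)$, the representation $(1+2x)\rho_v$ modulo $4$ has a normalized lift to $\Z_2$, and $\kappa((1+2x)\rho_v) = \kappa(\rho_v)$.
\end{prop}

\begin{proof}
For a finite $\F_2[I]$-module $M$ we have $H^2(I,M) = 0$ and $H^1(I,M) \cong M_I$.
Let $\alpha$ be a simple module, and put $k' = \End_I(\alpha)$ and $W' = W(k')$.
It follows that $\alpha$ has no extensions with other simple modules, and that its self-extensions form a line over $k'$.
It also follows that its universal deformation $\alpha_t$ is defined over $W'[[t-1]]$, where $t = \det \alpha_t(\tau)$.
Consequently $V = \F_2^n$ is a direct sum of uniserial $I$-modules $\alpha_t/(2,(t-1)^j)$, for various $\alpha$ and $j$.
The homomorphisms between such modules are given by polynomials in $t$ over $k'$.

By Clifford theory $\dim_{k'} \alpha = e \deg \theta$, where $\theta$ is an absolutely irreducible constituent of $\alpha|_P$ and $e$ is the length of its $I$-orbit.
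Put $\epsilon = -1$ if $e>1$ and all the lengths $j$ occurring with $\alpha$ are even, and $\epsilon = 1$ otherwise.
We lift $V|_I$ to
\[
\wt V = \bigoplus \alpha_t/(t-\epsilon)^j.
\]
On each summand $\tau$ has determinant $\epsilon^j = 1$ over $W'$.
Twisting by $\sigma$ permutes the $\alpha$ and replaces $t$ by $t^q$, which preserves the ideal $(t-\epsilon)$.
All homomorphisms between the summands lift, so $\rb(\sigma)$ lifts to an isomorphism $\Phi$ of $\wt V$ with its twist.
Every such $\Phi$ defines a lift of $\rb|_{\Gamma_v}$ with unramified determinant.
Replacing $\Phi$ by $(1+2y)\Phi$ with $y \in \End_I(\wt V)$, we obtain all its twists modulo $4$ by unramified classes.

We show that every $\Phi$ can be normalized without changing it modulo $4$.
Let $e_0$ be the greatest common divisor of the numbers $ej$.
Scalars from $1+4W'$ on the summands change $\det \Phi$ by any element of $U^{e_0}$, so we need $\det \Phi \in \pm q^m U^{e_0}$.
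By \eqref{Numerical} we may assume that the $\alpha$ form a single $\sigma$-orbit.
We may also assume that $e_0$ is even, so that $m \equiv n/2 \bmod e_0$.

If $e>1$, then $\alpha_t/(t-\epsilon)$ is induced, over $\Q_2^{\mathrm{ur}}$, from an extension of $\theta$ on which $\tau^e$ has determinant $-\epsilon$.
If some $j$ is odd, the second assertion of Proposition \ref{Wild} is therefore what we need.
Suppose that every $j$ is even.
The semisimplification of $\wt V \otimes \Q_2$ is that of $\bigoplus_j \bigoplus_{i=0}^{j-1} R_j \otimes \chi^{i}$, where $R_j$ is the subquotient formed by the tops of the summands of length $j$.
We have $\det R_j(\sigma) \in \pm U^e$, trivially if $e=1$ and by Proposition \ref{Wild} otherwise. Hence
\[
\det \Phi = \prod_j \det R_j(\sigma)^j \, q^{\dim R_j \cdot j(j-1)/2} \in \pm q^{n/2} U^{e_0}.
\]

Finally, lift the representation of $I$ to $\mathcal G$.
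The class $\kappa$ is the discrepancy at $\tau$ between the twist of this lift by $\sigma$ and its conjugate by $\Phi$.
So replacing $\Phi$ by $(1+2y)\Phi$ changes $\kappa$ by $(1+2y) \star \tau$.
This is additive in $y$, and $\End_I(\wt V)$ is spanned by nilpotent elements and by $W'$-scalars on single summands.
If $y$ is nilpotent, $1+2y$ has a square root in $\GL_n(\Q_2)$ commuting with $\tau$.
If $y$ is a scalar on a summand, $\tau$ lies in a product of special linear groups over $2$-adic fields that centralizes $y$, and this product is perfect.
In both cases $(1+2y) \star \tau = 0$.
\end{proof}

Above $2$ we use cyclotomic twists, as in \cite{Kh, CDF}.

\begin{prop} \label{Dyadic}
If $K$ is a number field, $v \mid 2\infty$, and $\rb(\Gamma_v)$ is cyclic, then $\rb|_{\Gamma_v}$ has a normalized lift to $\Z_2$.
\end{prop}

\begin{proof}
At an archimedean place we have a permutation module. Let $v \mid 2$.
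Each indecomposable summand is, over a finite field $k'$, the twist by a character of a unipotent uniserial module, say of length $j$.
We claim that the latter lifts to $W' = W(k')$ with successive quotients $\chi^{j-1}, \dots, \chi, 1$, the last one on top.
By induction and twisting, its radical $V'$ has a lift $\wt V'$ with quotient $W'(1)$.
By local duality $H^2(\Gamma_v,\wt V')/2 = H^2(\Gamma_v,V')$ is a line over $k'$, while $H^2(\Gamma_v,\wt V')$ maps onto $H^2(\Gamma_v,W'(1)) = W'$.
So $H^2(\Gamma_v,\wt V')$ is torsion-free, and the extension class in $H^1(\Gamma_v,V')$ lifts.

Let $\langle \chi \rangle$ be the projection of $\chi$ to $U$.
Twisting the summand by $\langle \chi \rangle^c$ with $c \in W'$ multiplies its determinant over $\Z_2$ by $\langle \chi \rangle^{j \operatorname{Tr} c}$.
By \eqref{Numerical}, such twists normalize the sum.
\end{proof}

\begin{prop} \label{Tame}
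Let $v$ be odd with $\rb$ unramified at $v$, and let $X \in A$ be nilpotent or idempotent and commute with $\rb(\sigma)$.
Then $\rb|_{\Gamma_v}$ has a normalized lift to $\Z_2$ in which $\tau \equiv 1+2X \bmod 4$.
\end{prop}

\begin{proof}
If $X$ is idempotent, lift its kernel and image separately, let $\tau$ act on them by $1$ and $-1$, and adjust the determinant of $\sigma$.
If $X$ is nilpotent, lift it to multiplication by $T$ on $\bigoplus \Z_2[T]/T^j$, and let $\tau$ act by $1+2T$.
The substitution $1+2T \mapsto (1+2T)^q$ is trivial modulo $2$ and has determinant $\prod q^{j(j-1)/2}$.
Let $\sigma$ act by its product with a $T$-linear lift of $\rb(\sigma)$.
The determinant of that lift lies in $\pm U^{\gcd(j)}$, so by \eqref{Numerical} we can normalize using scalars on the blocks.
\end{proof}

\section{The obstruction to a global lift}

Let $S$ be a finite nonempty set of places containing all those that are not odd, and let $\Gamma_S$ be the Galois group of the maximal extension unramified outside $S$.
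Let $\rho \colon \Gamma_S \to \GL_n(\Z/2^r)$ be a normalized lift of $\rb$.
Suppose that for each $v \in S$ we are given a normalized lift $\rho_v$ of $\rho|_{\Gamma_v}$ to $\Z_2$.
Put $M = A$ if $r=1$ and $M = \g$ if $r \geq 2$, and let $M^\vee = \Hom(M,\Z/2)$.

Choose a continuous map $s \colon \Gamma_S \to \GL_n(\Z/2^{r+1})$ lifting $\rho$ with $\chi^{-m} \det s = \pm 1$, and write
\[
s(g)s(h) = (1+2^r c(g,h))s(gh), \qquad s|_{\Gamma_v} = (1+2^r \phi_v)\rho_v.
\]
Then $c$ is a cocycle with values in $M$, and $d\phi_v = c|_{\Gamma_v}$.
For $x \in Z^1(\Gamma_S,M^\vee)$ there is a cochain $\varepsilon$ with $d\varepsilon = c \cup x$, because $H^3(\Gamma_S,\Z/2)$ is detected at the real places. Set
\begin{equation} \label{Ob}
\ob_\rho(x) = \sum_{v \in S} \inv_v(\varepsilon + \phi_v \cup x) \in \Z/2.
\end{equation}
By Brauer reciprocity this does not depend on $\varepsilon$, even if we allow $\varepsilon$ to take values in $\mu_4$.
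It defines a functional on $H^1(\Gamma_S,M^\vee)$, whose values do not change if we enlarge $S$ using unramified $\rho_v$.

Poitou--Tate duality \cite[Section 8.6]{NSW} says that $\ob_\rho = 0$ if and only if $c$ is the coboundary of a cochain that differs from each $\phi_v$ by a coboundary.
That is, $\rho$ has a normalized lift modulo $2^{r+1}$ on $\Gamma_S$ that agrees with each $\rho_v$ up to conjugation by a matrix in $1+2^rM$.

\begin{prop} \label{PT}
Suppose that there are $y_v \in H^1(\Gamma_v,M)$, and finitely many $g_i \in \Gamma$ and $X_i \in M^{g_i}$, such that
\[
\ob_\rho(x) = \sum_{v \in S} \inv_v(y_v \cup x) + \sum_i x(g_i)(X_i)
\]
for all $x$.
Then there are distinct places $w_i \notin S$, with Frobenius agreeing with $g_i$ in any given finite quotient of $\Gamma_S$, and a normalized lift of $\rho$ modulo $2^{r+1}$ with the following properties.
It agrees with $(1+2^r y_v)\rho_v$ at $v \in S$ in the above sense, it sends $\tau$ to $1+2^r X_i$ at $w_i$, and it is unramified elsewhere.
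\end{prop}

\begin{proof}
Choose the $w_i$ by Chebotarev's theorem, using a quotient through which all $x$ factor.
Twist $\rho_v$ by $y_v$, and at $w_i$ twist an unramified lift by a cocycle sending $\tau$ to $X_i$.
The obstruction for $S \cup \{w_i\}$, which depends only on the local lifts modulo $2^{r+1}$, now vanishes on classes unramified at every $w_i$.
At an odd place the unramified classes of $M$ and $M^\vee$ are exact annihilators.
So further unramified twists at the $w_i$ make the obstruction zero.
\end{proof}

\begin{prop} \label{FirstOb}
Let $r=1$, and let $d_v \in H^1(\Gamma_v,\Z/2)$ be $\det \rho_v$ modulo $4$. Then
\[
\ob_{\rb}(x) = \sum_{v \in S} \inv_v \big( \kappa((1+2x)\rho_v) + \kappa(\rho_v) + d_v \cup \tr x \big).
\]
\end{prop}

\begin{proof}
Lift $1+2x(g)$ to $\xi(g) \in \mathcal G$, and put $\eta(g,h) = \xi(g) \cdot {}^{s(g)}\xi(h) \cdot \xi(gh)^{-1} \in \Z/2$, where the superscript denotes conjugation.
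Computing $\xi(g) \cdot {}^{s(g)}(\xi(h) \cdot {}^{s(h)}\xi(l))$ in two ways, we get $d\eta = B(c \cup x)$ from Proposition \ref{Form}.
By the same proposition, $\eta + B(\phi_v \cup x)$ is the cochain on $\Gamma_v$ obtained by using $\rho_v$ in place of $s$.
It represents $\kappa((1+2x)\rho_v) + \kappa(\rho_v)$.

Write $\det s = (-1)^{t}$. Then $dt = \tr c$ and $t|_{\Gamma_v} = \tr \phi_v + d_v$.
The formula follows on taking $\varepsilon = \eta + t \cup \tr x$ in \eqref{Ob}.
\end{proof}

For $r \geq 2$ let $\Gamma$ act on $\wt \g = \mathfrak{sl}_n(\Z/4)$ through $\rho$.
Given an invariant $\lambda \in \g^\vee$, extend it from $\g \cong 2\wt\g$ to $\wt \lambda \in \Hom(\wt \g,\mu_4)$.
The coboundary $x_\lambda = d\wt\lambda$ is a cocycle with values in $\g^\vee$.
If $g$ fixes $\mu_4$ and $\rho(g) \equiv 1+2X \bmod 4$, then $x_\lambda(g)(Y) = \lambda([X,Y])$.

\begin{prop} \label{Bockstein}
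We have $\ob_\rho(x_\lambda) = 0$.
\end{prop}

\begin{proof}
The kernel of $\SL_n(\Z/2^{r+2}) \to \SL_n(\Z/2^r)$ is $\wt \g$.
So choosing $s$ modulo $2^{r+2}$ lifts $c$ and $\phi_v$ to $\wt\g$-valued cochains with $d \wt c = 0$ and $d \wt \phi_v = \wt c|_{\Gamma_v}$.
With $\varepsilon = \wt c \cup \wt \lambda$, the local cocycle in \eqref{Ob} is $d(\wt \phi_v \cup \wt \lambda)$.
\end{proof}

\section{Auxiliary primes} \label{Aux}

Let $L_\infty$ be the field cut out by $\rb$ and $\chi$.
Its Galois group over $K$ is topologically finitely generated.
We can thus fix a finite Galois subextension $L/K$, with group $G$, that splits $\rb$, contains $\mu_4$, and satisfies
\begin{equation} \label{Inflate}
H^1(G,\g^\vee) = H^1(\Gal(L_\infty/K),\g^\vee).
\end{equation}
Let $\Gamma_L$ be its absolute Galois group.
Let $S$ be as before, so that $L/K$ is unramified outside $S$, and let $\Sigma \supseteq S$ be finite.
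Let $D$ be the $\F_2[G]$-module with basis the places of $L$ above $\Sigma \setminus S$.
We write $[\pi,\fq] \in \F_2$ for the quadratic residue symbol.

The use of three primes below goes back to Shafarevich, see \cite[Sections 9.5 and 9.6]{NSW}.
The evaluation of the symbol at an involution is in the spirit of \cite{FIMR}.

\begin{prop} \label{Scholz}
Let $y \in D$, and let $L'/L$ be a finite Galois extension unramified outside $\Sigma$.
Suppose that in $\Gal(L'/L)^{\mathrm{ab}}$ the inertia groups above $\Sigma \setminus S$ have order at most $2$, and that $\prod_\fq \tau_\fq^{y_\fq} = 1$ there.
Then there is $\pi \in L^\times$ such that:
\begin{enumerate}
\item $\pi$ is a square at all places above $S$, and $[\pi,\fq] = y_\fq$ above $\Sigma \setminus S$;
\item outside $S$ the divisor of $\pi$ is $\fp_1+\fp_2+\fp_3$, where the $\fp_i$ split completely in $L'$ and lie above distinct places outside $\Sigma$ that split completely in $L$;
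\item $[\pi,g\fp_i] = 0$ for all $i$ and all $g \in G \setminus \{1\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider first elements satisfying (1) whose divisor outside $S$ is a single prime $\fp$.
The existence of such an element prescribes the Frobenius of $\fp$ in a finite abelian extension of $L$.
The prescribed value is the Artin symbol of an id\`ele that is a nonsquare unit on the support of $y$ and $1$ elsewhere.
By hypothesis this symbol is trivial in $\Gal(L'/L)^{\mathrm{ab}}$.
So there are infinitely many such $\fp$ of degree one over $K$ that split completely in $L'$.
We can also prescribe the symbols of $\pi$ at finitely many places outside $\Sigma$.

For two such elements, Hilbert reciprocity gives $[\pi,g\fp'] = [\pi',g^{-1}\fp]$.
In particular the function $f(g) = [\pi,g\fp]$ on $G \setminus \{1\}$ satisfies $f(g) = f(g^{-1})$.
We claim that it vanishes on every involution $g$.
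Write $L = L^g(\sqrt\Delta)$, put $t = \pi + g\pi$ and $\nu = \pi \cdot g\pi$, and consider the Hilbert symbols $(2t,-\Delta\nu)$ over $L^g$.
Above $S$ we can write $\pi = (a+b\sqrt\Delta)^2$, so $\nu$ is a square, $2t = 4(a^2+\Delta b^2)$, and the symbol is trivial.
Elsewhere $\Delta$ has even valuation, so the symbol is trivial where $t$ and $\nu$ are units.
Where $t$ is not a unit, $\nu$ is one, and $-\Delta\nu$ is a square because $(t^2-4\nu)/\Delta$ is.
At the remaining place, below $\fp$, the symbol is $[2,\fp] + [g\pi,\fp]$.
Since $[2,\fp]=0$ by reciprocity for $(2,\pi)$, the claim follows.

For each function $f$ that occurs we can therefore fix $l \colon G \to \F_2$ with $f(g) = l(g) + l(g^{-1})$.
Choose elements as above one after another, over distinct places of $K$.
Whenever a function $f$ has so far occurred once, at $\fp_1$, require the next element to satisfy $[\pi,g\fp_1] = l(g)$ for all $g$.
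Whenever it has occurred twice, at $\fp_1$ and then $\fp_2$, require $[\pi,g\fp_1] = l(g^{-1})$ and $[\pi,g\fp_2] = l(g)$.
Eventually some $f$ occurs three times.
The product of the three elements has symbol $f(g)+l(g)+l(g^{-1}) = 0$ at each $g\fp_i$ with $g \neq 1$.
\end{proof}

Now let $\rho$ be a normalized lift of $\rb$ modulo $2^r$, with $r \geq 2$, unramified outside $\Sigma$.
On $\Gamma_L$ write $\rho \equiv 1+2\alpha \bmod 4$, and define $G$-equivariant maps
\[
\partial \colon D \to A, \quad \partial \fq = \alpha(\tau_\fq), \qquad \beta \colon D \otimes A \to \g, \quad \beta(y \otimes Y) = [\partial y,Y].
\]
Every $X \in A$ of rank one is conjugate to $E_{11}$ or to $E_{12}$.
We write $\wt X$ for a lift that is conjugate to the same matrix under $\GL_n(\Z_2)$.
We call $\rho$ \emph{rich} if for each such $X$ we are given a place $\fq_X \in D$, together with a normalized lift of $\rho$ at $\fq_X$ to $\Z_2$ in which $\tau$ acts by $1-2\wt X$.
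The $\fq_X$ are required to lie above distinct places of $K$ that split completely in $L$.

The centralizer of $\wt X$ maps onto that of $X$ and contains an idempotent of rank one.
So if $Y$ commutes with $X$, there is $z \equiv 1+2^j Y \bmod 2^{j+1}$ commuting with $\wt X$ and having determinant $\pm 1$, provided that $Y \in \g$ or $j=1$.
Multiplying the image of $\sigma$ by $z$ gives another local lift of the same kind.
We call this \emph{shifting by $Y$} at $\fq_X$.

Let $M = \g$; if $r=2$ we also allow $M = A$.
Take finitely many $y_i \in \ker \partial$ and $X_i \in M$ of rank one, and let $L'$ be the extension of $L(\mu_{2^r})$ cut out by $\rho$.
Each $y_i$ satisfies the hypothesis of Proposition \ref{Scholz} if $r=2$, and by Proposition \ref{Frattini} also if $\rho$ is rich.
In these cases choose elements $\pi_i$ successively, each with symbol $0$ at all conjugates of the primes used before.
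Put
\[
b_L = \sum_i \pi_i \otimes X_i \in H^1(\Gamma_L,M), \qquad b = \operatorname{cor} b_L \in H^1(\Gamma,M).
\]
We say that $b$ is \emph{attached} to $\sum_i y_i \otimes X_i$.
By the double coset formula it is trivial at $S$.
At $\Sigma \setminus S$ it is unramified, and is the image of $\sum_i y_i \otimes X_i$ in
\[
(D \otimes M)_G = \bigoplus_{v \in \Sigma \setminus S} H^1_{\mathrm{ur}}(\Gamma_v,M).
\]
It ramifies only below the primes of the $\pi_i$.
At a prime of $\pi_i$, condition (3) and reciprocity give $b(\tau) = X_i$, and $b(\sigma) = 0$ for a suitable $\sigma$.
There $\rho$ is trivial and $q \equiv 1 \bmod 2^r$.
So, in a basis in which $\wt X_i$ is $E_{11}$ or $E_{12}$, the representation $(1+2^{r-1}b)\rho$ has the normalized local lift
\begin{equation} \label{Standard}
\tau \mapsto 1 - 2^{r-1}\wt X_i, \qquad \sigma \mapsto \operatorname{diag}(q,1,q^{m-1},1,\dots,1).
\end{equation}

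In particular, let $r=2$, let $y_i=0$, and let $X_i$ range over all matrices of rank one.
We see that any lift modulo $4$ can be made rich without changing it locally at $\Sigma$, and with normalized lifts at all the new places.

\begin{prop} \label{Surgery}
Let $\rho$ be rich, and let $\omega \in D \otimes M$ satisfy $\beta(\omega) = 0$.
Then there are $Y_X \in M$ commuting with $X$ such that
\[
\omega' = \omega + \sum_X \fq_X \otimes Y_X \in \ker \partial \otimes M.
\]
In particular there is a class $b$ attached to $\omega'$.
At $\Sigma \setminus S$, twisting by $b$ amounts to twisting by the image of $\omega$ in $(D \otimes M)_G$ and shifting at the $\fq_X$.
\end{prop}

\begin{proof}
By Proposition \ref{Bracket} we can write $(\partial \otimes 1)\omega = \sum_X X \otimes Y_X$.
Expand $\omega'$ in a basis of $M$ consisting of matrices of rank one.
\end{proof}

We next determine how $b$ affects the obstruction.
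Suppose that every place of $\Sigma \setminus S$ splits completely in $L$.
A cocycle $x \in Z^1(G,\g^\vee)$ vanishes on the decomposition groups at these places, so $\ob_\rho(x)$ depends only on the local lifts chosen at $S$.
Fix a place $\fq_v$ above each $v \in \Sigma \setminus S$, and define a functional on $D \otimes \g$ by
\[
h_x(g\fq_v \otimes Y) = x(g)\big(\beta(g\fq_v \otimes Y)\big).
\]

\begin{prop} \label{Variation}
Let $b \in H^1(\Gamma,\g)$ be attached to $\omega'$, and suppose that $\rho$ and $\rho' = (1+2^{r-1}b)\rho$ have normalized lifts to $\Z_2$ at every place.
If the lifts for $\rho'$ at $S$ are suitable conjugates of those for $\rho$, then
\[
\ob_{\rho'}(x) = \ob_\rho(x) + h_x(\omega') + f_b(x), \qquad x \in Z^1(G,\g^\vee).
\]
Here $f_b = 0$ if $r \geq 3$, and $f_b$ is independent of the lift $\rho$ if $r=2$.
\end{prop}

\begin{proof}
Let $\hat b \in Z^1(\Gamma,\F_2[G] \otimes \g)$ correspond to $b_L$ under Shapiro's lemma, so that its augmentation represents $b$.
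For $v \in S$ write $\hat b = d\hat a_v$ on $\Gamma_v$, and let $a_v$ be the augmentation of $\hat a_v$.
Lift $\hat b$ and $\hat a_v$ to $\hat b'$ and $\hat a'_v$ with values in $\Z[G] \otimes \wt\g$, with augmentations $\wt b$ and $\wt a_v$. Define
\[
2\hat c = d\hat b', \qquad 2\hat\phi_v = \hat b' - d\hat a'_v,
\]
and let $c_1$ and $\phi_{1,v}$ be the augmentations of $\hat c$ and $\hat\phi_v$.

For $\rho'$ use the map $(1+2^{r-1}\wt b + 2^r e(b))s$ and the local lifts $u_v^{-1}\rho_v u_v$, where $u_v = 1+2^{r-1}\wt a_v$.
Here $e \colon \g \to A$ corrects the determinant: it is zero if $r \geq 3$, and $e(Y) = \tr(\wedge^2 Y)E_{11}$ if $r=2$.
Multiplying out, we see that for $r \geq 3$ the pair $(c,\phi_v)$ changes by $(c_1,\phi_{1,v})$.
For $r=2$ there is the additional term
\[
\big(b \cup b + d(e(b)), \ e(b) + a_v b \big),
\]
which involves only $\rb$, $b$ and $a_v$. We define $f_b(x)$ to be its contribution to \eqref{Ob}.

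It remains to find the contribution of $(c_1,\phi_{1,v})$.
The functional $h(g \otimes Z) = x(g)(Z)$ on $\F_2[G] \otimes \g$ has as its coboundary the pullback of $x$.
So we may take $\varepsilon = \hat c \cup h$.
At $v \in S$ the local cocycle is $d(\hat\phi_v \cup h)$.
The other places in the sum split completely in $L$, and each contributes $\sum_g x(g)(Z_{g\fq_v})$.
Here $Z_\fq \in \g$ is the invariant at $\fq$ of the image of $b_L$ under the connecting map of $0 \to \g \to \wt\g \to \g \to 0$.
Since $\mu_4 \subset L$, the characters $\pi_i$ lift to $\Z/4$, so this image is $\sum_i [\alpha,X_i] \cup \pi_i$.
Its invariants vanish at the new places, where $\alpha$ is trivial.
Above $\Sigma \setminus S$ they are $Z_\fq = \sum_i [\pi_i,\fq] \, [\partial \fq,X_i]$.
The total is $h_x(\omega')$.
\end{proof}

\begin{prop} \label{Onto}
Let $\rho$ be rich, and let $\ell$ be a functional on $H^1(G,\g^\vee)$.
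There is $\omega \in D \otimes \g$, trivial in $(D \otimes \g)_G$, with $\beta(\omega) = 0$ and $h_x(\omega) = \ell(x)$ for all $x$.
The element $\omega'$ of Proposition \ref{Surgery} also satisfies $h_x(\omega') = \ell(x)$.
\end{prop}

\begin{proof}
Write $\ell(x) = \sum_g x(g^{-1})(Z_g)$ with $Z_g \in \g$.
As $\ell$ kills coboundaries, $\sum_g (g-1)Z_g = 0$.
By richness we can choose $\omega_g \in D \otimes \g$ with $\beta(\omega_g) = Z_g$, and we put $\omega = \sum_g (g-1)\omega_g$.
Then $\beta(\omega)=0$, and the cocycle relation gives $h_x((g-1)\omega_g) = x(g)(gZ_g) = x(g^{-1})(Z_g)$.
Finally, $h_x(\fq_X \otimes Y_X) = 0$ because $[X,Y_X]=0$.
\end{proof}

\section{Proof of Theorem \ref{LocalGlobal}}

The condition is clearly necessary.
Let $\rho$ be a lift modulo $4$ satisfying it, and choose $S$ so that $\rho$ is unramified outside $S$.
Call a normalized lift $\rho_r$ modulo $2^r$ \emph{good} if it has the following properties:
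\begin{enumerate}
\item it is unramified outside a finite set $\Sigma \supseteq S$, where $\Sigma \setminus S$ splits completely in $L$;
\item it is rich;
\item it has normalized lifts to $\Z_2$ at all places, for which $\ob_{\rho_r}$ vanishes on $H^1(G,\g^\vee)$.
\end{enumerate}
It suffices to construct good lifts $\rho_r$ for all $r \geq 2$, each lifting the previous one.

We begin with $r=2$.
For each functional $\ell$ on $H^1(G,\g^\vee)$, make $\rho$ into a rich lift $\rho^\ell$ as in Section \ref{Aux}, using pairwise disjoint sets of new places.
Let $\Sigma$ consist of $S$ and all these places.
Then $D = \bigoplus_\ell D_\ell$, and the map $\partial$ of $\rho^\ell$ vanishes on the summands other than $D_\ell$.
Apply Propositions \ref{Onto} and \ref{Surgery} to $\rho^\ell$ and the functional $\ell + \ob_{\rho^\ell}$, obtaining $\omega'_\ell \in D_\ell \otimes \g$.

The sum $\sum_\ell \omega'_\ell$ lies in $\ker\partial \otimes \g$ for every $\rho^\ell$.
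Attach a single class $b$ to it, taking for $L'$ the compositum of the fields belonging to the $\rho^\ell$.
Each $(1+2b)\rho^\ell$ is rich and has normalized lifts at all places.
By Proposition \ref{Variation}, its obstruction on $H^1(G,\g^\vee)$ is $\ell + f_b$, where $f_b$ does not depend on $\ell$.
The choice $\ell = f_b$ gives a good lift $\rho_2$.

Now let $\rho_r$ be good, and let $L'$ be the extension of $L(\mu_{2^{r+1}})$ cut out by $\rho_r$.
We claim that $\ob_{\rho_r}(x) = 0$ for every $x \in H^1(\Gamma_\Sigma,\g^\vee)$ such that
\begin{equation} \label{Conditions}
x|_{\Gamma_{L'}} = 0, \qquad x(\tau_{\fq_X})(Y) = 0 \ \text{ for all } X \text{ and all } Y \in \g \text{ commuting with } X.
\end{equation}
By Proposition \ref{Frattini}, the group $H = \Gal(L'/L(\mu_{2^{r+1}}))$ has abelianization $A$.
So the restriction of $x$ to $H$ is an invariant bilinear form on $A \times \g$.
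By Proposition \ref{Bracket}, this form is $\lambda([X,Y])$ for a unique, hence invariant, $\lambda \in \g^\vee$.
Thus $x - x_\lambda$ is trivial on $H$, and lies in $H^1(G,\g^\vee)$ by \eqref{Inflate}.
The claim follows from goodness and Proposition \ref{Bockstein}.

Consequently $\ob_{\rho_r}$ is a sum of the functionals that define \eqref{Conditions}.
These are $x \mapsto x(g_i)(X_i)$, with $g_i \in \Gamma_{L'}$ and $X_i \in \g$ of rank one, and the pairings with shifts at the $\fq_X$.
Proposition \ref{PT} gives a rich lift of $\rho_r$ modulo $2^{r+1}$ that has normalized lifts to $\Z_2$ at $\Sigma$.
Its further ramification is at places $w_i$ that split completely in $L'$.
At a place $\fq_i$ above $w_i$ it is given by $\tau \mapsto 1+2^rX_i$ and $\sigma \mapsto 1+2^rY_i$, for some $Y_i \in \g$.

Add the $w_i$ to $\Sigma$.
Since $\partial\fq_i = 0$, Proposition \ref{Surgery} applies to $\omega = \sum_i \fq_i \otimes Y_i$, and replaces every $Y_i$ by $0$.
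By \eqref{Standard}, with $r+1$ in place of $r$, the resulting representation has normalized lifts to $\Z_2$ at all places.
Enlarge $\Sigma$ again.
As $r+1 \geq 3$, Propositions \ref{Onto}, \ref{Surgery} and \ref{Variation} provide one more twist by $1+2^r b$ that preserves these properties and cancels the obstruction on $H^1(G,\g^\vee)$.
This gives a good lift $\rho_{r+1}$ of $\rho_r$. \qed

\section{Proof of Theorem \ref{Main}}

If $K$ has characteristic $2$, then $\Gamma$ has $2$-cohomological dimension at most $1$, and there is no obstruction.
If $n \leq 2$, the map $\GL_n(\Z) \to \GL_n(\F_2)$ has a section.
In the remaining cases we construct a lift modulo $4$ as in Theorem \ref{LocalGlobal}.

Choose $S$ so that $\rb$ is unramified outside $S$, and take the local lifts $\rho_v$ from Propositions \ref{Minimal} and \ref{Dyadic}.
Consider the pairs $(g,X)$ for which $\rb(g)$ is unipotent and $X \in A^g$ is nilpotent or idempotent.
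Suppose that $x \in H^1(\Gamma_S,A)$ is unramified at the odd places and satisfies $\tr(x(g)X) = 0$ for all these pairs.
For fixed $g$ the matrices $X$ span $A^g$, whose annihilator is $(g-1)A$.
So $x$ is inflated from $\rb(\Gamma)$, and is trivial on its cyclic $2$-subgroups, hence on all its cyclic subgroups.
By our assumption, $x$ is trivial at every place that is not odd.
At the odd places $d_v \cup \tr x = 0$, as both factors are unramified.
Propositions \ref{FirstOb} and \ref{Minimal} now give $\ob_{\rb}(x) = 0$.

It follows that Proposition \ref{PT} applies, with pairs $(g_i,X_i)$ as above, with $y_v$ unramified at the odd places, and with $y_v = 0$ at the others.
We obtain a lift $\rho$ modulo $4$ that has normalized lifts to $\Z_2$ everywhere except possibly at the places $w_i$.
Make $\rho$ rich as in Section \ref{Aux}, which preserves this property.

At $w_i$, Proposition \ref{Tame} gives a normalized lift $\rho_i$ of $\rb$ that agrees with $\rho$ on inertia.
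Write $\rho(\sigma) = (1+2Y_i)\rho_i(\sigma)$ modulo $4$.
Let $o \in H^2(\Gamma,\g)$ be the obstruction to a normalized lift of $\rho$ modulo $8$.
It is locally trivial away from the $w_i$.
At $w_i$, lift $\tau$ to $\rho_i(\tau)$ and $\sigma$ to $z\rho_i(\sigma)$, where $z \equiv 1+2Y_i \bmod 4$ and $\det z = \pm 1$.
The relation $\sigma\tau\sigma^{-1}\tau^{-q}$ then evaluates to the commutator $1+4[X_i,Y_i]$.
So for every invariant $\lambda \in \g^\vee$, Brauer reciprocity gives
\[
0 = \sum_v \inv_v \lambda(o) = \sum_i \lambda([X_i,Y_i]).
\]

Let $\fq_i$ be the place of $L$ determined by our decomposition group at $w_i$, and put $\omega = \sum_i \fq_i \otimes Y_i$.
We have shown that $\beta(\omega)$ is trivial in $\g_G$.
Since $\beta$ is surjective, we can arrange that $\beta(\omega) = 0$ without changing the image of $\omega$ in $(D \otimes A)_G$.
Let $b$ be the class given by Proposition \ref{Surgery}.
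Then $(1+2b)\rho$ is conjugate to $\rho_i$ modulo $4$ at each $w_i$, and has normalized lifts to $\Z_2$ at all other places.
Theorem \ref{LocalGlobal} completes the proof. \qed

\begin{thebibliography}{FIMR}

\bibitem[A1]{A1} \emph{Lifting mod $p$ Galois representations over global fields with prescribed ramification}, arXiv:2612.37126.

\bibitem[A2]{A2} \emph{Lifting mod $p$ Galois representations over global fields}, arXiv:2612.44356.

\bibitem[Bo]{Bo} G. B\"ockle, \emph{Lifting mod $p$ representations to characteristics $p^2$}, J. Number Theory 101 (2003).

\bibitem[BGS]{BGS} M. Bre\v{s}ar, M. Gra\v{s}i\v{c}, J. S\'anchez Ortega, \emph{Zero product determined matrix algebras}, Linear Algebra Appl. 430 (2009).

\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[CDF]{CDF} A. Conti, C. Demarche, M. Florence, \emph{Lifting Galois representations via Kummer flags}, preprint (2024).

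\bibitem[DS]{DS} R. K. Dennis, M. R. Stein, \emph{$K_2$ of discrete valuation rings}, Adv. Math. 18 (1975).

\bibitem[FKP]{FKP} N. Fakhruddin, C. Khare, S. Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).

\bibitem[FIMR]{FIMR} J. Friedlander, H. Iwaniec, B. Mazur, K. Rubin, \emph{The spin of prime ideals}, Invent. Math. 193 (2013).

\bibitem[Kh]{Kh} C. Khare, \emph{Base change, lifting, and Serre's conjecture}, J. Number Theory 63 (1997).

\bibitem[KL]{KL} C. Khare, M. Larsen, \emph{Liftable groups, negligible cohomology and Heisenberg representations}, arXiv:2009.01301.

\bibitem[KLR]{KLR} C. Khare, M. Larsen, R. Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. 127 (2005).

\bibitem[MS]{MS} A. Merkurjev, F. Scavia, \emph{The lifting problem for Galois representations}, arXiv:2501.18906.

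\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem[NP]{NP} S. Nikoloski, S. Patrikis, \emph{Lifting mod $p^n$ Galois representations}, arXiv:2610.23579.

\bibitem[PR]{PR} B. Poonen, E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).

\bibitem[Ra]{Ra} R. Ramakrishna, \emph{Lifting Galois representations}, Invent. Math. 138 (1999).

\bibitem[SS]{SS} W. Sawin, M. Shusterman, \emph{Hecke's theorem on the different for $3$-manifolds}, preprint (2022).

\bibitem[Sc]{Sc} F. Scavia, \emph{The lifting problem for Galois representations of global fields}, arXiv:2611.17255.

\end{thebibliography}

\end{document}
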